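\documentclass{article}
\usepackage[british]{babel}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[comma,square,numbers]{natbib}
\usepackage{hyperref}

\newcommand{\mc}{\mathcal}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\hh}{\mathsf h}
\newcommand{\Op}{O_\prec}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\diverg}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title{Critical Fluctuations and Phase Diffusion in Deterministic Coupled Maps via Noisy Observations}
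\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a uniformly expanding system of $N$ mean-field coupled maps, with no noise in its dynamics, obeys a Langevin equation at all times. Its state follows the self-consistent transfer operator (STO) up to a martingale increment of size $N^{-1/2}$, whose accumulated covariance we identify. No stability of the STO is assumed. We use this equation to describe the finite system when the STO is only marginally stable. At a bifurcation, the rescaled state converges to the normal form of the STO driven by white noise. At a supercritical pitchfork, for instance, the order parameter has size $N^{-1/4}$, relaxes in a time $N^{1/2}$, and has under the SRB measure the quartic law of the critical Curie--Weiss model. Along an attracting invariant circle of the STO, the phase of the collective oscillation performs a Brownian motion on the time scale $N$. We give explicit examples.
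\end{abstract}

\tableofcontents

\section{Introduction}

When $N$ identical chaotic maps interact through a mean field, their distribution is transported, in the limit $N\to\infty$, by a nonlinear operator on measures called the self-consistent transfer operator (STO); see \cite{Ta} for a survey. For weakly coupled expanding maps the STO has a single attracting fixed point \cite{Ke}. As the coupling grows, this fixed point may lose stability and others may appear \cite{BKZ,BL}. Stability at strong coupling can be decided through the differential of the STO \cite{CGT1} or through cone contractions \cite{CGT2}. In \cite{CGT2}, Castorrini, Galatolo and Tanzi also construct a noisy system in which a stable fixed point of the STO is visible at finite $N$ only as a transient. The STO therefore does not determine the long-time behaviour of the finite system, and one would like to know which equation does.

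The available results on finite-size corrections concern bounded times or a contracting STO. Gaussian fluctuations on a fixed time interval are proved in \cite{Ch,ETT}. Propagation of chaos uniformly in time is proved in \cite{ETT} for weak coupling and in \cite{TT} for maps with noise. These results do not apply at a bifurcation, or along a collective oscillation. There the STO has a neutral direction, and the finite-size errors accumulate over a number of steps that is a power of $N$.

For particles driven by noise this regime is classical. At the critical temperature the Curie--Weiss magnetisation has fluctuations of size $N^{-1/4}$ with a quartic law \cite{EN}. Dawson found the corresponding dynamics on the time scale $N^{1/2}$ \cite{Da}. Collective phases diffuse on the time scale $N$ \cite{BGP,LP}. Physicists treat the finite size of a deterministic system as a weak noise in the same way (see e.g.\ \cite{PK}), and Bardet, Keller and Zweim\"uller \cite{BKZ} pointed out the resemblance between the pitchfork bifurcation of their STO and the Curie--Weiss model. To our knowledge none of these limit laws has been proved for smooth deterministic coupled maps. The stochastic proofs rest on It\^o's formula, and a deterministic system comes with no martingale. Moreover, its orbits separate from the mean-field orbits after a time of order $\log N$, far shorter than the times of interest.

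In this paper we construct the missing martingale. Theorem \ref{Thm:Langevin} shows that the empirical measure stays within $O(N^{-1/2})$ of a smooth random density that solves a Langevin equation. The equation holds at all times and under the SRB measure, whatever the dynamics of the STO, and it comes with an It\^o formula. We deduce that near a bifurcation the finite system converges to the normal form of the STO plus white noise, with a Green--Kubo covariance (Theorem \ref{Thm:Critical}). When the critical fixed point is globally attracting, the SRB measure converges to the stationary law of this diffusion (Theorem \ref{Thm:SRB}). Finally, quasi-periodic collective oscillations lose their phase by Brownian diffusion on the time scale $N$ (Theorem \ref{Thm:Phase}).

The idea is to measure the empirical distribution at every step with an independent error of size $N^{-1/2}$, and to follow the conditional law of the system given the measurements. The measurements do not act on the dynamics. They are precise enough to concentrate the mean field, so we need neither a weak coupling nor a mixing estimate for the $N$-dimensional map. They reveal so little about any single unit that the expansion keeps the conditional densities smooth. Conditioning on side information to remove correlations is the idea behind the pinning lemma \cite{Mo} and one approach to stochastic localisation \cite{EM}. The regularity of filters for expanding maps of fixed dimension is used in \cite{BD}. Regularity bounds independent of $N$ appear, for weak coupling, in \cite{ETT}.

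Our standing assumption is that the finite system is smooth and expanding, uniformly in $N$. It allows the bifurcations just mentioned, as the examples show. It excludes couplings strong enough to synchronise the units, such as the one that produces a stable Dirac mass in \cite{CGT2}.

\section{Coupled Maps and the Differentials of their STO}\label{Sec:Setup}

This section describes the systems we consider and computes the drift and the covariance that will enter the Langevin equation.

\begin{definition}
Let $S\in C^\infty(\T^n\times\R^q,\T^n)$ and $H\in C^\infty(\T^n\times\T^n,\R^q)$. For a probability measure $\mu$ on $\T^n$ put
\[
T_\mu(y):=S\Big(y,\int H(y,y')\,d\mu(y')\Big),\qquad \mc T\mu:=(T_\mu)_*\mu .
\]
We call $\mc T$ the STO. The finite system is the map $F$ of $(\T^n)^N$ given by
\[
F_i(x):=T_{\mu_x}(x_i),\qquad \mu_x:=\frac1N\sum_{l=1}^N\delta_{x_l}.
\]
\end{definition}

We write $x(t)=F^t(x(0))$ and $\mu_t=\mu_{x(t)}$, so that $\mu_{t+1}=\mc T\mu_t$ exactly. Only $x(0)$ is random. Fix a norm on $\R^n$ and give $(\R^n)^N$ the norm $|v|_1=\sum_i|v_i|$. We assume throughout:
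\begin{itemize}
\item[(E)] There are $C>0$ and $\rho<1$ such that, for all $\mu,y,N,x$ and $j\ge1$,
\[
\|DT_\mu(y)^{-1}\|\le\rho,\qquad \|DF^j(x)^{-1}\|_{\ell^1\to\ell^1}\le C\rho^j .
\]
\end{itemize}
The choice $S(y,u)=f(y+\delta u)$ gives the systems of \cite{CGT2}. They satisfy (E) if $f$ expands by a factor $\sigma$ and $|\delta|(|\partial_1H|_\infty+|\partial_2H|_\infty)<1-\sigma^{-1}$. By (E), the iterates of Lebesgue measure under $F$ converge to the unique absolutely continuous invariant probability \cite{KS}, which we call the SRB measure. The functions $S$ and $H$ may depend smoothly on a parameter $\lambda$ in a compact neighbourhood of $0\in\R^{q'}$. All assumptions and constants are then uniform in $\lambda$.

We denote by $\|\cdot\|_r$ the $C^r$ norm, by $\|\cdot\|_-$ the $H^{-n}$ norm, and by $C_0^r$ the $C^r$ functions of zero mean. The norm $\|\cdot\|_-$ metrises weak convergence of probability measures. Let $(e_k)_{k\in\Z^n}$ be the real Fourier basis, with $|k|$ the maximum norm. A bilinear map $B$ that is bounded on some $C^r$ is applied to a smooth function $g$ of two variables by $B[g]=\sum\hat g(k,k')B[e_k,e_{k'}]$. On a bounded subset of $C^\infty$, interpolation gives, for any $r$ and $r'$,
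\begin{equation}\label{Eq:Interp}
\|v\|_{r'}\le C\|v\|_r^{3/4}.
\end{equation}

Call a map between spaces of $C^\infty$ functions \emph{smooth} if for all $r$ and $j$ there is $r'$ for which it is of class $C^j$ from $C^{r'}$ to $C^r$, with derivatives bounded on bounded sets. The inverse branches of $T_h$ depend smoothly on $h$, so $\mc T$ is smooth near the probability densities. Let $P_h$ be the transfer operator of $T_h$, and let $Y_v(y)$ be the derivative of $T_h(y)$ with respect to $h$ in the direction $v$. Differentiating $\int\psi\circ T_h\,dh$ for a test function $\psi$ gives
\begin{gather}
D\mc T(h)=P_h+R_h,\qquad R_hv:=-\diverg P_h(hY_v),\label{Eq:D1}\\
D^2\mc T(h)[v,v]=-2\diverg P_h(vY_v)+K_h[v,v].\label{Eq:D2}
\end{gather}
In $R_h$ and $K_h$ the argument $v$ occurs only through its integral against $H$. Hence these operators have smooth kernels, and both formulas make sense for measures $v$.

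\begin{definition}
For a smooth probability density $h$ let $\Gamma(h):=\int(\delta_y-h)^{\otimes2}h(y)\,dy$ be the covariance of one sample from $h$, and put
\[
b(h):=\tfrac12D^2\mc T(h)[\Gamma(h)],\qquad Q(h):=D\mc T(h)^{\otimes2}\Gamma(h)-\Gamma(\mc Th).
\]
\end{definition}

Although $\Gamma(h)$ is singular on the diagonal, $b(h)$ and $Q(h)$ are not.

\begin{lemma}\label{Lem:Q}
The maps $b$ and $Q$ are smooth, with values in $C^\infty(\T^n)$ and $C^\infty(\T^{2n})$. If $\ell$ is a continuous complex linear functional on $C_0^\infty$ and $\phi(y):=\ell(R_h(\delta_y-h))$, then
\begin{equation}\label{Eq:Qell}
(\ell\otimes\bar\ell)\,Q(h)=\int|\phi|^2h+2\re\ell\big(P_h(h\bar\phi)\big).
\end{equation}
\end{lemma}
\begin{proof}
In $b(h)$, the first term of \eqref{Eq:D2} contributes $-\diverg P_h(hZ)$, where $Z(y)=Y_{\delta_y-h}(y)$ is smooth. The second term has a smooth kernel. Since $P_h\delta_y=\delta_{T_hy}$, we have $P_h^{\otimes2}\Gamma(h)=\Gamma(\mc Th)$. Therefore
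\[
Q(h)=(P_h\otimes R_h+R_h\otimes P_h+R_h\otimes R_h)\Gamma(h).
\]
With $k(y,y'):=R_h(\delta_y-h)(y')$, the first summand is $P_h$ applied to $h(y)k(y,y')$ in the variable $y$. The second is its transpose, and the third is $\int k(y,\cdot)^{\otimes2}h(y)\,dy$. This proves smoothness, and applying $\ell\otimes\bar\ell$ gives \eqref{Eq:Qell}.
\end{proof}

\section{A Langevin Equation for the Finite System}

We now construct the martingale on which the rest of the paper relies.

A probability density $\varrho$ on $(\T^n)^N$ is \emph{regular} if it is symmetric and every partial derivative of order $j$ is bounded in modulus by $A_j\varrho$, with constants $A_j$ independent of $N$. For example, $h^{\otimes N}$ is regular if $\log h$ ranges in a bounded subset of $C^\infty$.

For random functions $X_t$ we write $X_t=\Op(N^{-\alpha})$ if, for all $r$, $s$ and $\epsilon>0$,
\[
\sup_t\big(\E\|X_t\|_r^s\big)^{1/s}\le C_{r,s,\epsilon}N^{-\alpha+\epsilon}.
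\]
We use the same notation for random numbers and vectors. Fix $r$, $\epsilon$ and finitely many such estimates. By Markov's inequality, the bounds $\|X_t\|_r\le N^{-\alpha+\epsilon}$ then hold for all $0\le t\le N^2$ on an event of probability $1-O(N^{-10})$. We call it the \emph{good event}.

\begin{theorem}\label{Thm:Langevin}
Assume (E) and let $x(0)$ have a regular density. On an extension of the probability space there are a filtration $(\mc F_t)$, adapted probability densities $h_t$, and adapted functions $g_t\in C^\infty(\T^{2n})$ with zero marginals, such that the following hold.
\begin{itemize}
\item[i)] The $h_t$ lie in a bounded subset $\mc K$ of $C^\infty$ that does not depend on $N$ or $t$. Moreover $g_t=\Op(N^{-1})$, and $\E\|\mu_t-h_t\|_-^s\le C_sN^{-s/2}$ for all $s$ and $t$.
\item[ii)] The increment $\xi_{t+1}:=h_{t+1}-\E[h_{t+1}|\mc F_t]$ is $\Op(N^{-1/2})$, and
\begin{equation}\label{Eq:Langevin}
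h_{t+1}=\mc Th_t+\xi_{t+1}+\frac1Nb(h_t)+\frac12D^2\mc T(h_t)[g_t]+\Op(N^{-3/2}).
\end{equation}
\item[iii)] Its covariance satisfies
\begin{equation}\label{Eq:Cov}
\E[\xi_{t+1}^{\otimes2}+g_{t+1}|\mc F_t]=D\mc T(h_t)^{\otimes2}g_t+\frac1NQ(h_t)+\Op(N^{-3/2}).
\end{equation}
\end{itemize}
The SRB measure has a regular density. If $x(0)$ has this law, then $(h_t,g_t,\xi_t)_{t\in\Z}$ can be taken stationary.
\end{theorem}

We never need to compute $g_t$. The next statement shows that it can be absorbed in a small correction of the observable.

\begin{corollary}[It\^o formula]\label{Cor:Ito}
Let $\Phi$ be a real $C^3$ function with bounded derivatives on a convex open subset $\mc U$ of some $C^r$, and put $\widehat\Phi(h,g):=\Phi(h)+\frac12D^2\Phi(h)[g]$. On the event that $\mc Th_t$ and $h_{t+1}$ belong to $\mc U$,
\begin{align*}
\widehat\Phi(h_{t+1},g_{t+1})={}&\widehat{\Phi\circ\mc T}(h_t,g_t)+\frac1N\Big(D\Phi\,b(h_t)+\frac12D^2\Phi[Q(h_t)]\Big)\\
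&+D\Phi\,\xi_{t+1}+\frac12D^2\Phi[\chi_{t+1}]+\Op(N^{-3/2}).
\end{align*}
Here the derivatives of $\Phi$ are taken at $\mc Th_t$, and $\chi_{t+1}=\Op(N^{-1})$ is a martingale difference.
\end{corollary}
\begin{proof}
Expand the left-hand side at $\mc Th_t$ using \eqref{Eq:Langevin}. The second-order terms add up to $\frac12D^2\Phi[\xi_{t+1}^{\otimes2}+g_{t+1}]$. Let $\chi_{t+1}$ be the expression in brackets minus its conditional mean, and use \eqref{Eq:Cov}. By the chain rule, the terms containing $g_t$ add up to $\frac12D^2(\Phi\circ\mc T)(h_t)[g_t]$.
\end{proof}

The proof of Theorem \ref{Thm:Langevin} has two steps. We first show that the dynamics preserves regularity even if the density is reweighted at every step. We then choose observations that concentrate the empirical measure and whose likelihoods are admissible weights.

\subsection{Regularity of conditional densities}

\begin{lemma}\label{Lem:Regular}
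Let $\varrho_0$ be regular. Let $\Lambda_0,\dots,\Lambda_t$ be symmetric functions on $(\T^n)^N$ whose partial derivatives of each order $j\ge1$ are bounded by a constant depending only on $j$. Then the probability density proportional to
\begin{equation}\label{Eq:Weighted}
x\mapsto\sum_{x'\in F^{-t}(x)}\frac{\varrho_0(x')}{|\det DF^t(x')|}\exp\sum_{s=0}^t\Lambda_s(F^sx')
\end{equation}
is regular, with constants independent of $t$.
\end{lemma}
\begin{proof}
We use the differential calculus of the normed space $((\R^n)^N,|\cdot|_1)$. There, the norm of a $j$-th derivative is comparable, uniformly in $N$, to the largest norm of a partial derivative of order $j$.

Let $\partial_I$ be a partial derivative of order $j\ge1$ involving exactly the units in the set $I$. The map $F_i$ depends on the other units only through an average, so $|\partial_IF_i|\le C_jN^{-\#(I\setminus\{i\})}$. Summing,
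\begin{equation}\label{Eq:Sums}
\sum_i|\partial_IF_i|\le C_j,\qquad\sum_{i,l}|\partial_l\partial_IF_i|\le C_j .
\end{equation}
By the first bound and (E), the map $F$ and its local inverses have bounded derivatives of every order. A derivative of $\log|\det DF|$ is a sum of boundedly many terms $\pm\operatorname{tr}(B\,\partial_IDF)$, where $B$ is a product of copies of $DF^{-1}$ and of derivatives of $DF$. The entries of $B$ are bounded because $B$ is bounded on $\ell^1$. By the second bound in \eqref{Eq:Sums}, $\log|\det DF|$ has bounded derivatives of every positive order.

Let $G_s$ be a local inverse of $F^s$. We claim that $\|D^jG_s\|\le C_j\rho^s$. For $j=1$ this is (E). For $j>1$, write $G_{s+1}=G\circ G_s$ with $G$ a local inverse of $F$. Then $D^jG_{s+1}-DG\cdot D^jG_s$ is a sum of terms each containing at least two lower-order derivatives of $G_s$, so it is $O(\rho^{2s})$ by induction on $j$. Iterating in $s$ and using (E), we get $\|D^jG_s\|\le C\sum_{i<s}\rho^{s-i-1}\rho^{2i}$, which proves the claim.

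Locally, the logarithm of a summand in \eqref{Eq:Weighted} is a sum over $s\le t$ of functions with bounded derivatives composed with $G_s$. Its derivatives are therefore bounded by convergent geometric series. Each summand thus has its partial derivatives of order $j$ bounded by a constant times itself, and this property is preserved by sums. Symmetry is clear.
\end{proof}

Taking $\Lambda_s=0$, the law of $x(t)$ is regular with constants $\bar A_j$ independent of $t$. Starting from Lebesgue measure and letting $t\to\infty$, the SRB measure is regular too. Note that the inequalities defining regularity pass to marginals.

\subsection{Noisy observations of the empirical measure}

Choose integers $j_N\to\infty$ so slowly that $\bar A_{j_N}\le N^{1/2}$ for large $N$, and put $K_N:=N^{1/j_N}$. Let $\zeta_{t,k}$ be independent random variables, independent of $x(0)$, with density $\mathsf p(u)$ proportional to $\exp(-\sqrt{1+u^2})$. The observations are
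\[
y_{t,k}:=\sqrt N\,\mu_t(e_k)+\zeta_{t,k},\qquad |k|\le K_N,
\]
and $\mc F_t$ is generated by the observations made up to time $t$.

By Bayes' formula, the conditional density of $x(t)$ given $\mc F_t$ is proportional to \eqref{Eq:Weighted} with
\[
\Lambda_s(x)=\sum_{|k|\le K_N}\log\mathsf p\big(y_{s,k}-\sqrt N\mu_x(e_k)\big).
\]
All derivatives of positive order of $\log\mathsf p$ are bounded. So the partial derivatives of order $j$ of $\Lambda_s$ are $O(K_N^{n+j}N^{-1/2})$, whatever the values of the observations. As $K_N=N^{o(1)}$, Lemma \ref{Lem:Regular} applies, and the conditional density is regular with deterministic constants.

We define $h_t$ to be its one-unit marginal and $h_t^{\otimes2}+g_t$ its two-unit marginal. Both $h_t$ and $g_t$ are bounded in $C^\infty$. Put $\Delta_t:=\mu_t-h_t$. By symmetry,
\begin{equation}\label{Eq:Moments}
\E[\Delta_t|\mc F_t]=0,\qquad\E[\Delta_t^{\otimes2}|\mc F_t]=\Big(1-\frac1N\Big)g_t+\frac1N\Gamma(h_t).
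\end{equation}

\begin{lemma}\label{Lem:Conc}
For every $s\ge2$ we have $\|\Delta_t(e_k)\|_{L^s}\le C_sN^{-1/2}$, uniformly in $k$ and $t$. Consequently $\E\|\Delta_t\|_-^s\le C_sN^{-s/2}$.
\end{lemma}
\begin{proof}
Conditional expectation is a contraction in $L^s$. It therefore suffices to approximate $\mu_t(e_k)$ within $C_sN^{-1/2}$ by some $\mc F_t$-measurable variable. For $|k|\le K_N$ we take $N^{-1/2}y_{t,k}$.

For $|k|>K_N$ we take $0$. Under the law of $x(t)$, the conditional density of $x_i$ given $x_1,\dots,x_{i-1}$ has its derivatives of order $j$ bounded by $\bar A_j$ times itself. Integrating by parts $j_N$ times,
\[
\big|\E[e_k(x_i)|x_1,\dots,x_{i-1}]\big|\le\sqrt2\,\bar A_{j_N}K_N^{-j_N}\le\sqrt2\,N^{-1/2}.
\]
So $\mu_t(e_k)$ is within $\sqrt2N^{-1/2}$ of an average of $N$ bounded martingale differences, and Azuma's inequality applies. The last assertion follows from Minkowski's inequality, since $\sum_k(1+|k|)^{-2n}<\infty$.
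\end{proof}

The next lemma turns estimates on Fourier coefficients into estimates in $C^r$.

\begin{lemma}\label{Lem:Upgrade}
Let $X_t$ be random functions on a torus that lie in a fixed bounded subset of $C^\infty$. Suppose that for some $c$ and all $s$ we have $\|\hat X_t(k)\|_{L^s}\le C_s(1+|k|)^cN^{-\alpha}$. Then $X_t=\Op(N^{-\alpha})$.
\end{lemma}
\begin{proof}
Split the Fourier series at $|k|=N^\eta$. The low frequencies contribute at most $CN^{-\alpha+C'\eta}$ to the $L^s$ norm of $\|X_t\|_r$, with $C'$ independent of $\eta$. By the $C^\infty$ bound, the high frequencies contribute less than any power of $N$. Now take $\eta$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Langevin}]
Call an error \emph{weakly} $O(N^{-\alpha})$ if its Fourier coefficients obey the bound of Lemma \ref{Lem:Upgrade}. By \eqref{Eq:Moments} and Lemma \ref{Lem:Conc}, $g_t$ is weakly $O(N^{-1})$. This and the two lemmas prove i).

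The function $\mu\mapsto(\mc T\mu)(e_k)=\int e_k\circ T_\mu\,d\mu$ is smooth on $H^{-n}$. On the convex set of probability measures its first three derivatives are bounded by a fixed power of $1+|k|$. Since $\mu_{t+1}=\mc T(h_t+\Delta_t)$, Taylor's formula and Lemma \ref{Lem:Conc} give, weakly,
\begin{equation}\label{Eq:Taylor}
\mu_{t+1}=\mc Th_t+D\mc T(h_t)\Delta_t+\tfrac12D^2\mc T(h_t)[\Delta_t,\Delta_t]+O(N^{-3/2}).
\end{equation}
In particular $h_{t+1}-\mc Th_t=\mu_{t+1}-\mc Th_t-\Delta_{t+1}$ is weakly $O(N^{-1/2})$, and so is $\xi_{t+1}$. Now take the conditional expectation of \eqref{Eq:Taylor} given $\mc F_t$. The left-hand side becomes $\E[h_{t+1}|\mc F_t]$. By \eqref{Eq:Moments} we obtain \eqref{Eq:Langevin} with an error that is weakly $O(N^{-3/2})$.

For iii), we compute the conditional covariance of $\mu_{t+1}$ given $\mc F_t$ in two ways. By \eqref{Eq:Taylor} and \eqref{Eq:Moments} it equals, weakly,
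\[
D\mc T(h_t)^{\otimes2}\big(g_t+N^{-1}\Gamma(h_t)\big)+O(N^{-3/2}).
\]
By the orthogonal decomposition $\mu_{t+1}-\E[\mu_{t+1}|\mc F_t]=\xi_{t+1}+\Delta_{t+1}$ and \eqref{Eq:Moments} at time $t+1$, it also equals
\[
\E\big[\xi_{t+1}^{\otimes2}+g_{t+1}+N^{-1}\Gamma(h_{t+1})\,\big|\,\mc F_t\big]+O(N^{-2}).
\]
Weakly, $\Gamma(h_{t+1})=\Gamma(\mc Th_t)+O(N^{-1/2})$. Comparing the two expressions gives \eqref{Eq:Cov} with an error that is weakly $O(N^{-3/2})$.

By Lemma \ref{Lem:Q}, all the explicit terms in \eqref{Eq:Langevin} and \eqref{Eq:Cov} are bounded in $C^\infty$. So are the errors, and Lemma \ref{Lem:Upgrade} completes the proof of ii) and iii).

For the SRB measure, take a stationary orbit $(x(t))_{t\in\Z}$ in the natural extension and observe it at all times $t\in\Z$. The conditional law of $x(t)$ given the observations between times $t-j$ and $t$ is regular, uniformly in $j$. By martingale convergence, so is its limit as $j\to\infty$. The rest of the proof is unchanged.
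\end{proof}

\section{Critical Fluctuations at Bifurcations of the STO}

In this section the STO $\mc T_\lambda$ depends on a parameter and has a marginally stable fixed point at $\lambda=0$. We identify the behaviour of the finite system in the critical window.

\subsection{Normal forms and limit laws}

Let $h_*$ be a smooth probability density with $\mc T_0h_*=h_*$, and put $L:=D\mc T_0(h_*)$. Being invariant for an expanding map, $h_*$ is positive. We assume:
\begin{itemize}
\item[(B)] There is a continuous projection $\pi$ of $C_0^1$ onto a finite-dimensional space $E\subset C_0^\infty$ that commutes with $L$. The restriction $L|_E$ is an isometry for some inner product. For each $r\ge1$ there are $C$ and $\kappa<1$ with $\|L^j(1-\pi)v\|_r\le C\kappa^j\|v\|_r$.
\end{itemize}
By \eqref{Eq:D1}, $L$ is a compact perturbation of the transfer operator of an expanding map. So (B) says that $L$ has no eigenvalue outside the closed unit disc and that its eigenvalues on the unit circle are semisimple.

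The loss of derivatives in $\mc T$ is harmless for the Poincar\'e--Birkhoff procedure, which involves only finitely many Taylor coefficients. Give the weight $1$ to $v\in C_0^\infty$ and the weight $2$ to $\lambda$.

\begin{lemma}\label{Lem:NF}
Let $p\ge2$. There are continuous polynomial maps $\Phi(v,\lambda)$ on $C_0^\infty\times\R^{q'}$ and $\mc N(u,\lambda)$ on $E\times\R^{q'}$, with values in $E$, that have the following properties. All terms of $\Phi-\pi$ and of $\mc N$ have weight between $2$ and $p$, and $\mc N(Lu,\lambda)=L\mc N(u,\lambda)$. For some $r$, and uniformly for $h_*+v\in\mc K$, the point $u=\Phi(v,\lambda)$ satisfies
\begin{equation}\label{Eq:NF}
\Phi\big(\mc T_\lambda(h_*+v)-h_*,\lambda\big)=L\big(u+\mc N(u,\lambda)\big)+O\big((\|v\|_r+|\lambda|^{1/2})^{p+1}\big).
\end{equation}
\end{lemma}
\begin{proof}
With $\Phi=\pi$ and $\mc N=0$ the two sides agree at weight $1$. Suppose that they agree up to weight $j-1$, and let $\Psi$ be the part of weight $j$ of the left side minus the right side. We need terms $\Phi_j$ and $\mc N_j$ of weight $j$ with
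\[
\Phi_j(Lv,\lambda)-L\Phi_j(v,\lambda)-L\mc N_j(\pi v,\lambda)=-\Psi(v,\lambda).
\]
Split $\Psi(v,\lambda)=\Psi(\pi v,\lambda)+\Psi'(v,\lambda)$. The polynomial $\Psi'$ vanishes on $E$, so by (B) the series $\sum_{i\ge0}L^{-i-1}\Psi'(L^iv,\lambda)$ converges to a continuous polynomial. It solves the equation for $\Psi'$, with no contribution to $\mc N_j$.

The other part belongs to the finite-dimensional space of polynomials of weight $j$ on $E\times\R^{q'}$. On this space the operator $A\Psi:=L^{-1}\Psi\circ L$ is semisimple, so the space is the sum of the kernel and the range of $A-1$. The component in the kernel gives $\mc N_j$, and the component in the range is removed by $\Phi_j$. After $p-1$ steps, Taylor's formula gives \eqref{Eq:NF}.
\end{proof}

We call $\mc N$ a normal form of order $p$. The critical scales of amplitude and time are
\[
a:=N^{-1/(p+1)},\qquad T_N:=a^{1-p}=Na^2 .
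\]
We run the system of size $N$ at a parameter $\lambda_N$, and assume:
\begin{itemize}
\item[(V)] $\lambda_N=O(a^2)$, and the polynomials $V_N(z):=a^{-p}\mc N(az,\lambda_N)$ converge to a polynomial $V$ on $E$.
\end{itemize}
The standard cases are listed below. There $\alpha$ is the rescaled distance from the bifurcation. In the last line $z,\alpha,c$ are complex, and the critical eigenvalue is not a root of unity of order at most $4$.
\begin{center}
\begin{tabular}{lccccc}
&$p$&$a$&$T_N$&$\lambda_N$&$V(z)$\\\hline
fold&2&$N^{-1/3}$&$N^{1/3}$&$N^{-2/3}$&$\alpha+cz^2$\\
pitchfork, period doubling&3&$N^{-1/4}$&$N^{1/2}$&$N^{-1/2}$&$\alpha z-cz^3$\\
Neimark--Sacker&3&$N^{-1/4}$&$N^{1/2}$&$N^{-1/2}$&$\alpha z-c|z|^2z$
\end{tabular}
\end{center}

The covariance of the noise is
\[
\Sigma:=\lim_{J\to\infty}\frac1J\sum_{j=1}^J(L^{-j}\pi)^{\otimes2}Q(h_*)\in E\otimes E .
\]
It is given by a Green--Kubo formula for a single unit. Indeed, let $\ell=\ell\circ\pi$ satisfy $\ell L=e^{i\beta}\ell$, and let $\phi$ be as in Lemma \ref{Lem:Q} with $h=h_*$. By \eqref{Eq:D1}, $\ell(v)=\sum_{j\ge0}e^{-i(j+1)\beta}\int\phi\,P_{h_*}^jv$. Hence \eqref{Eq:Qell} becomes
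\begin{equation}\label{Eq:GK}
(\ell\otimes\bar\ell)\Sigma=\lim_{J\to\infty}\frac1J\int\Big|\sum_{j<J}e^{-ij\beta}\phi\circ T_{h_*}^j\Big|^2h_* .
\end{equation}
The averaging in $\Sigma$ decouples distinct eigenvalues, so $\Sigma\ge0$. The limit equation on $E$ is
\begin{equation}\label{Eq:SDE}
dz=V(z)\,d\tau+\Sigma^{1/2}dW,
\end{equation}
where $W$ is a standard Brownian motion.

\begin{theorem}\label{Thm:Critical}
Assume (E), (B) and (V). Let the $x_i(0)$ be independent with density $h_*+az_0$, where $z_0\in E$, and let $z$ solve \eqref{Eq:SDE} with $z(0)=z_0$. The systems and $z$ can be realised on one probability space so that almost surely, for every $T$ smaller than the explosion time of $z$,
\[
\sup_{\tau\le T}\big\|a^{-1}(\mu_t-h_*)-L^tz(\tau)\big\|_-\longrightarrow0,\qquad t=\lfloor\tau T_N\rfloor .
\]
\end{theorem}

For the invariant measure we need two further assumptions, the first of which is global.
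\begin{itemize}
\item[(G)] $\mc T_0^jh\to h_*$ weakly, uniformly on bounded sets of $C^\infty$ probability densities.
\item[(D)] $\Sigma$ is nondegenerate, and $\langle z,V(z)\rangle\le C-c|z|^{p+1}$ for some $C,c>0$.
\end{itemize}
Under (D), equation \eqref{Eq:SDE} does not explode and has a unique invariant probability $\nu$ \cite{Kh}.

\begin{theorem}\label{Thm:SRB}
Assume (E), (B), (V), (G) and (D), and let $x(0)$ be distributed according to the SRB measure. Then $a^{-1}(\mu_0-h_*)$ converges in law in $H^{-n}$ to $\nu$. The conclusion of Theorem \ref{Thm:Critical} holds with $z$ the stationary solution of \eqref{Eq:SDE}. If $\dim E=1$, the density of $\nu$ is proportional to $\exp\big(2\Sigma^{-1}\int_0^zV\big)$.
\end{theorem}

At a supercritical pitchfork, with $V(z)=\alpha z-cz^3$, this density is proportional to $\exp[(\alpha z^2-cz^4/2)/\Sigma]$. This is the critical law of the Curie--Weiss model.

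\subsection{Convergence of the dynamics}

Both proofs start by writing the Langevin equation in normal coordinates. Fix a large $r$ and put
\[
v_t:=h_t-h_*,\qquad w_t:=\|v_t\|_r+a,\qquad u_t:=\Phi(v_t,\lambda_N),\qquad\gamma_t:=\pi^{\otimes2}g_t .
\]
The $w_t$ are bounded, and $|u_t-\pi v_t|\le Cw_t^2$.

\begin{lemma}\label{Lem:Coord}
There are martingale differences $M_{t+1}=\Op(N^{-1/2})$ such that
\begin{align}
&|u_{t+1}-L(u_t+\mc N(u_t,\lambda_N))-M_{t+1}|\le Cw_t^{p+1}+\Op(N^{-1}),\label{Eq:Centre}\\
&\E[M_{t+1}^{\otimes2}|\mc F_t]=L^{\otimes2}\gamma_t-\E[\gamma_{t+1}|\mc F_t]+\frac{\pi^{\otimes2}Q(h_*)}N+w_t\Op(N^{-1}),\label{Eq:Bracket}\\
&\|(1-\pi)v_t\|_r\le C\kappa^t\|(1-\pi)v_0\|_r+C\sum_{s<t}\kappa^{t-s}\big(w_s^{3/2}+\Op(N^{-1/2})\big).\label{Eq:Stable}
\end{align}
\end{lemma}
\begin{proof}
Write $\mc T=\mc T_{\lambda_N}$. By \eqref{Eq:Langevin}, $h_{t+1}=\mc Th_t+\xi_{t+1}+\Op(N^{-1})$. Expand $\Phi$ at $\mc Th_t-h_*$ and use \eqref{Eq:NF}. This gives \eqref{Eq:Centre} with $M_{t+1}:=D_v\Phi(\mc Th_t-h_*,\lambda_N)\xi_{t+1}$.

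For $r$ large, $D_v\Phi(\mc Th_t-h_*,\lambda_N)-\pi$ and $\pi D\mc T(h_t)-L\pi$ are $O(w_t)$ as operators from $C^r_0$ to $E$. Also $\pi^{\otimes2}Q(h_t)=\pi^{\otimes2}Q(h_*)+O(w_t)$, and $N^{-1/2}\le w_t$. So \eqref{Eq:Bracket} follows from \eqref{Eq:Cov}.

By Taylor's formula and \eqref{Eq:Interp}, for some $r'$,
\[
\|\mc Th_t-h_*-Lv_t\|_r\le C(\|v_t\|_{r'}^2+|\lambda_N|)\le Cw_t^{3/2}.
\]
Hence $\|v_{t+1}-Lv_t\|_r\le Cw_t^{3/2}+\Op(N^{-1/2})$, and (B) gives \eqref{Eq:Stable}.
\end{proof}

We use the martingale central limit theorem \cite[Theorem VIII.3.33]{JS} in the following form. If a sequence of square-integrable martingales starts at $0$, satisfies the Lindeberg condition, and has predictable brackets converging in probability to $\tau\Sigma$, then it converges in law to $\Sigma^{1/2}W$. Applying this after conditioning on events of $\mc F_0$ shows that the limit is independent of the initial data.

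\begin{proof}[Proof of Theorem \ref{Thm:Critical}]
We prove the result for any regular initial laws such that $a^{-1}v_0$ converges in law, in $C^r$, to a random point $z_0\in E$. This covers the statement. Indeed, for independent data Lemmas \ref{Lem:Conc} and \ref{Lem:Upgrade} give $v_0=az_0+\Op(N^{-1/2})$, and $N^{-1/2}\le a^{3/2}$.

Put $\eta=1/(4p)$ and let $\vartheta$ be the first time at which $w_t>a^{1-\eta}$. On the good event $w_\vartheta\le Ca^{1-\eta}$, unless $\vartheta=0$, which has vanishing probability. By \eqref{Eq:Stable} and the bound on $u_t-\pi v_t$,
\begin{equation}\label{Eq:Slaved}
\|v_t-u_t\|_r=o(a)\quad\text{in probability, uniformly for }t\le\min(\vartheta,N).
\end{equation}

We first identify the noise. Let $W^N_t:=a^{-1}\sum_{s=1}^tL^{-s}M_s$ for $t\le\vartheta$. Continue it after $\vartheta$ with independent Gaussian increments of covariance $\Sigma/T_N$. Put $\bar\gamma_s:=(L^{-s})^{\otimes2}\gamma_s$. By \eqref{Eq:Bracket}, the bracket of $W^N$ at a time $t\le\min(\vartheta,TT_N)$ is
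\[
\frac N{T_N}\sum_{s<t}\big(\bar\gamma_s-\E[\bar\gamma_{s+1}|\mc F_s]\big)+\frac1{T_N}\sum_{s=1}^t(L^{-s}\pi)^{\otimes2}Q(h_*)+\Op(a^{1-\eta}).
\]
The first sum is $\bar\gamma_0-\bar\gamma_t$ plus a martingale with increments $\Op(N^{-1})$. By Doob's inequality, the first term is $O(N^\epsilon T_N^{-1/2})$ in probability, which tends to $0$ for small $\epsilon$. The second term is $t\Sigma/T_N+o(1)$. The increments of $W^N$ are $\Op(T_N^{-1/2})$, so the Lindeberg condition holds. Thus $W^N_{\lfloor\tau T_N\rfloor}$ converges in law to $\Sigma^{1/2}W(\tau)$, jointly with $a^{-1}v_0$, and $W$ is independent of $z_0$.

Now let $z^N_t:=a^{-1}L^{-t}u_t$. Since $\mc N$ commutes with $L$, summing \eqref{Eq:Centre} gives, for $t\le\min(\vartheta,TT_N)$ and on the good event,
\[
z^N_t=z^N_0+\frac1{T_N}\sum_{s<t}V_N(z^N_s)+W^N_t+O\big(a^{1-\eta(p+1)}+aN^\epsilon\big).
\]
The error tends to $0$. By Skorokhod's representation we may assume that $z_0^N$, $W^N$, this error, the one in \eqref{Eq:Slaved}, and $\sup_{t\le N}a^{-1}\|\mu_t-h_t\|_-$ all converge almost surely. The last of these tends to $0$ by Theorem \ref{Thm:Langevin} i).

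Let $T$ be smaller than the explosion time of $z$. Then $z$ is bounded on $[0,T]$, and $V_N\to V$ in $C^1$ on bounded sets. By Gronwall's inequality, $z^N_{\lfloor\tau T_N\rfloor}-z(\tau)\to0$ uniformly for $\tau\le\min(T,\vartheta/T_N)$. By \eqref{Eq:Slaved}, $w_t=O(a)$ on this interval, so $\vartheta>TT_N$ for large $N$. Finally $\mu_t-h_*=aL^tz^N_t+o(a)$ in $H^{-n}$.
\end{proof}

\subsection{Convergence of the SRB measure}

Here we use the stationary version of Theorem \ref{Thm:Langevin}. The main point is that the SRB measure lives at scale $a$.

\begin{lemma}\label{Lem:Tight}
Under the assumptions of Theorem \ref{Thm:SRB},
\[
\E\|v_0\|_r^{p+1}=O(a^{p+1}),\qquad\E\|(1-\pi)v_0\|_r^{p+1}=o(a^{p+1}).
\]
\end{lemma}
\begin{proof}
Put $A:=\|w_0\|_{L^{p+1}}$, so that $A\ge a$. We have $\mu_0=\mc T_{\lambda_N}^j\mu_{-j}$, and $\mc T_\lambda\mu$ is uniformly continuous in $(\lambda,\mu)$ for the weak topology. Outside an event of probability $O(N^{-10})$, both $\mu_{-j}-h_{-j}$ and $\mu_0-h_0$ are $o(1)$ in $H^{-n}$. Choosing $j$ by (G), we can therefore make $h_0$ as close to $h_*$ as we wish in $H^{-n}$. Since $h_0\in\mc K$, the same is true in $C^r$. Thus $\mathbb P(w_0>\eta)=O(N^{-10})$ for each fixed $\eta>0$, and
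\begin{equation}\label{Eq:Higher}
\E w_0^s=o(A^{p+1})\quad\text{for every }s>p+1 .
\end{equation}
Let $t\to\infty$ in \eqref{Eq:Stable} and use stationarity and \eqref{Eq:Higher}. This gives
\begin{equation}\label{Eq:StableStat}
\E\|(1-\pi)v_0\|_r^{p+1}=o(A^{p+1}),\qquad\text{and hence}\qquad A\le a+C\|u_0\|_{L^{p+1}}+o(A).
\end{equation}

Next take the trace and the expectation of \eqref{Eq:Bracket}. The terms in $\gamma$ cancel, because $L|_E$ is an isometry and $\gamma_t$ is stationary. So $\E|M_1|^2\le CN^{-1}+CN^{-1+\epsilon}A$.

The $V_N$ have degree at most $p$ and their coefficients converge. So (D) holds for $V_N$, with uniform constants, when $N$ is large. Rescaling,
\[
\langle u_0,\mc N(u_0,\lambda_N)\rangle\le Ca^{p+1}-c|u_0|^{p+1},\qquad|\mc N(u_0,\lambda_N)|\le Cw_0^p .
\]
Now compute $\E|u_1|^2$ from \eqref{Eq:Centre}. The increment $M_1$ is orthogonal to $\mc F_0$-measurable variables, $\E|u_1|^2=\E|u_0|^2$, and $2p\ge p+2$. We obtain
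\[
c\,\E|u_0|^{p+1}\le Ca^{p+1}+C\,\E w_0^{p+2}+CN^{-1+\epsilon}A .
\]
The last term is at most $CaN^\epsilon A^{p+1}$, because $N^{-1}=a^{p+1}\le aA^p$. With \eqref{Eq:Higher} and \eqref{Eq:StableStat} we conclude that $A^{p+1}\le Ca^{p+1}+o(A^{p+1})$. Hence $A=O(a)$, and \eqref{Eq:StableStat} gives the second claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:SRB}]
By Lemma \ref{Lem:Tight}, $a^{-1}v_0$ is tight in $C^r$, and any limit law $\nu'$ is carried by $E$. By \eqref{Eq:Centre}, $u_1=Lu_0+o(a)$ in probability, so $\nu'$ is invariant under $L$.

Along the subsequence defining $\nu'$, the proof of Theorem \ref{Thm:Critical} shows that $a^{-1}L^{-t}u_t$, with $t=\lfloor\tau T_N\rfloor$, converges in law to $z(\tau)$. Here $z$ solves \eqref{Eq:SDE} with initial law $\nu'$. On the other hand, $u_t$ is stationary and the $L^{-t}$ are isometries preserving $\nu'$. So the same variable converges in law to $\nu'$. Thus $\nu'$ is invariant for \eqref{Eq:SDE}, and $\nu'=\nu$. The formula in dimension one is the usual stationary density of a diffusion on the line.
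\end{proof}

\subsection{An example with a quartic law}\label{Sec:Example}

We describe a family of systems for which all the assumptions can be checked by hand. For $\theta\in\C$ with $|\theta|\le1/10$, define a circle diffeomorphism $G_\theta$ by
\[
G_\theta^{-1}(y)=y+\pi^{-1}\im(\bar\theta e^{2\pi iy}).
\]
(In exponentials and prefactors, $\pi$ is the number.) It carries Lebesgue measure to the density $1+2\re(\bar\theta e^{2\pi iy})$. Let $m(\mu):=\big(\int e^{2\pi iy_j}d\mu\big)_{j\le n}\in\C^n$. Take a smooth map $\Theta:\C^n\to\C^n$ with $|\Theta_j|\le1/10$ and $\|D\Theta\|_{\ell^1\to\ell^1}\le3/2$, and put
\begin{equation}\label{Eq:Family}
T_\mu(y):=\big(G_{\Theta_j(m(\mu))}(5y_j)\big)_{j\le n}.
\end{equation}
Differentiating the relation $G_{\Theta_j}^{-1}(F_{ij})=5x_{ij}$, with the $\ell^1$ norm on $\R^n$, gives
\[
\tfrac65|DF\,v|_1\ge(5-2\|D\Theta\|)|v|_1\ge2|v|_1 .
\]
Each $T_\mu$ expands by at least $25/6$. So (E) holds.

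Let $P$ be the transfer operator of $y\mapsto5y$, let $G_\Theta$ be the product of the maps $G_{\Theta_j}$, and put $\hh(m):=\prod_j\big(1+2\re(\bar m_je^{2\pi iy_j})\big)$. Then $m(\hh(m))=m$ and $P\hh(m)=1$. With $\Theta$ evaluated at $m(h)$,
\begin{equation}\label{Eq:Explicit}
\mc Th=\hh(\Theta)+(G_\Theta)_*(Ph-1).
\end{equation}
So the densities $\hh(m)$ form an invariant manifold, on which $\mc T$ acts as $\Theta$. Along any orbit, $Ph-1$ evolves by the transfer operators of the expanding maps $5G_\Theta$. It therefore decays exponentially, by loss of memory for sequences of expanding maps \cite{OSY}. The Lasota--Yorke inequalities extend this decay to every $C^r$.

\begin{example}\label{Ex:Quartic}
Let $B$ be a real symmetric $n\times n$ matrix and, for small $\lambda$, take
\[
\Theta_j(m)=\tfrac1{10}\tanh\big(10\re(m_j+\lambda(Bm)_j)\big),\qquad\lambda_N=N^{-1/2}.
\]
Then $h_*=1$. With $\iota:=D\hh(0)$ we have $Lv=Pv+\iota(\re m(v))$, and hence
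\[
L^jv=P^jv+\iota\sum_{i<j}\re m(P^iv).
\]
Since $\|P^jv\|_r\le C5^{-j}\|v\|_r$ on $C_0^r$, (B) holds with $E=\iota(\R^n)$ and $L|_E=I$. We identify $E$ with $\R^n$. The coordinate functionals have $\phi=\cos2\pi y_j$ in \eqref{Eq:GK}, and $P\phi=0$. So $\Sigma=\frac12I$.

For real $m$, the vector $\Theta(m)-m$ equals $\lambda Bm-\frac{100}3m^3$ up to terms of weight $5$, the cube being taken coordinatewise. Restricting \eqref{Eq:NF} to the densities $\hh(m)$ and comparing weights $2$ and $3$, we find that this polynomial is the normal form of order $3$. Thus (V) and (D) hold with $V(z)=Bz-\frac{100}3z^3$. At $\lambda=0$ we have $|\Theta_j(m)|<|m_j|$ whenever $m_j\ne0$. Together with \eqref{Eq:Explicit} and the decay of $Ph-1$, this gives (G).

By Theorem \ref{Thm:SRB}, under the SRB measure the vector with coordinates $N^{-3/4}\sum_i\cos2\pi x_{ij}(\lfloor\tau\sqrt N\rfloor)$ converges to the stationary solution of
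\[
dz=\big(Bz-\tfrac{100}3z^3\big)d\tau+2^{-1/2}dW .
\]
Its law has density proportional to $\exp\big(2\langle z,Bz\rangle-\frac{100}3\sum_jz_j^4\big)$. For $n=1$ this is Dawson's critical equation \cite{Da}. When $B$ is a graph Laplacian plus a constant, it is the Langevin dynamics of the lattice $\phi^4$ model.
\end{example}

\section{Phase Diffusion for Collective Oscillations}

We finally consider an STO, at a fixed coupling, that has an attracting invariant circle. The relevant time is now of order $N$, so every term of \eqref{Eq:Langevin} contributes to the limit.

\subsection{Brownian motion of the phase}

We assume:
\begin{itemize}
\item[(C)] There are an irrational $\omega$ and a smooth embedding $\theta\mapsto\hh_\theta$ of $\T$ in the smooth positive probability densities, with $\mc T\hh_\theta=\hh_{\theta+\omega}$. Write $L_\theta:=D\mc T(\hh_\theta)$ and $L^j_\theta:=D\mc T^j(\hh_\theta)$. There is a smooth family of linear functionals $\ell_\theta$ on $C_0^\infty$ with $\ell_\theta(\partial_\theta\hh_\theta)=1$ and $\ell_{\theta+\omega}L_\theta=\ell_\theta$. For each large $r$ there are $C$ and $\kappa<1$ with $\|L_\theta^jv\|_r\le C\kappa^j\|v\|_r$ on $\ker\ell_\theta$.
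\end{itemize}

\begin{theorem}\label{Thm:Phase}
Assume (E) and (C), and let the $x_i(0)$ be independent with density $\hh_{\theta_*}$. The systems and a standard Brownian motion $W$ can be realised on one probability space so that almost surely, for every $T$,
\[
\sup_{\tau\le T}\big\|\mu_t-\hh_{\theta_*+t\omega+c\tau+\sigma W(\tau)}\big\|_-\longrightarrow0,\qquad t=\lfloor\tau N\rfloor .
\]
With $\Phi$ as in Lemma \ref{Lem:Phase} below, the constants are
\begin{align*}
\sigma^2&=\int_\T\ell_{\theta+\omega}^{\otimes2}Q(\hh_\theta)\,d\theta,\\
c&=\int_\T\Big(\ell_{\theta+\omega}\,b(\hh_\theta)+\tfrac12D^2\Phi(\hh_{\theta+\omega})[Q(\hh_\theta)]\Big)d\theta .
\end{align*}
\end{theorem}

We will apply the It\^o formula to a phase function that is accurate to second order. Let $r$ be large. By the implicit function theorem, every density $C^r$-close to the circle can be written uniquely as $h=\hh_\theta+v$ with $\ell_\theta(v)=0$ and $v$ small. The coordinates $(\theta,v)$ are as differentiable as we need, and $\|v\|_r$ is comparable to the distance from $h$ to the circle.

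\begin{lemma}\label{Lem:Phase}
For $r$ large there is a $\T$-valued function $\Phi=\theta+O(\|v\|_r^2)$ on a $C^r$-neighbourhood of the circle with the following properties. Both $\Phi$ and $\Psi:=\Phi\circ\mc T-\Phi-\omega$ are $C^3$ with bounded derivatives. On the circle, $\Psi$ vanishes together with its first two derivatives.
\end{lemma}
\begin{proof}
Let $(\theta',v')$ be the coordinates of $\mc T(\hh_\theta+v)$, and put $B_\theta:=\frac12\ell_{\theta+\omega}D^2\mc T(\hh_\theta)$. Expanding the equation $\ell_{\theta'}(\mc Th-\hh_{\theta'})=0$ and using $\ell_{\theta+\omega}L_\theta v=0$, we get
\[
\theta'=\theta+\omega+B_\theta[v,v]+O(\|v\|_r^3),\qquad v'=L_\theta v+O(\|v\|_r^2).
\]
The second estimate holds in any fixed $C^{r_0}$ norm once $r$ is large. Let $\Pi_\theta v:=v-\ell_\theta(v)\partial_\theta\hh_\theta$ and define
\[
q_\theta(v):=\sum_{j\ge0}B_{\theta+j\omega}[L_\theta^j\Pi_\theta v,L_\theta^j\Pi_\theta v].
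\]
The operator $L^j_\theta\Pi_\theta$ is the product of the $j$ factors $L_{\theta+i\omega}\Pi_{\theta+i\omega}$. By Leibniz's rule, its $k$-th derivative in $\theta$ is a sum of $j^k$ products, each with at most $k$ differentiated factors. By (C) it is $O(j^k\kappa^j)$, for some $\kappa<1$, with a loss of derivatives that depends only on $k$. So $q$ is smooth.

On $\ker\ell_\theta$ we have $q_\theta(v)-q_{\theta+\omega}(L_\theta v)=B_\theta[v,v]$. Therefore $\Phi:=\theta+q_\theta(v)$ gives $\Psi=O(\|v\|_r^3)$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Phase}]
Fix $T$, a large $r$ and a small $\epsilon$, and write $h_t=\hh_{\theta_t}+v_t$. By Lemmas \ref{Lem:Conc} and \ref{Lem:Upgrade}, $h_0-\hh_{\theta_*}=\Op(N^{-1/2})$.

We first show that $h_t$ stays near the circle. For fixed $j$, \eqref{Eq:Langevin} gives $h_{t+j}=\mc T^jh_t+\Op(N^{-1/2})$. Choose $j$ large and use Taylor's formula, \eqref{Eq:Interp} and (C). On the good event, as long as $v_t$ is small,
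\[
\|v_{t+j}\|_r\le\tfrac12\|v_t\|_r+C\|v_t\|_r^{3/2}+CN^{-1/2+\epsilon}.
\]
At the intermediate times the same bound holds with a constant in place of $\frac12$. Let $\vartheta$ be the first time at which $h_t$ is farther than $N^{-1/2+2\epsilon}$ from the circle. It follows that $\mathbb P(\vartheta\le TN)\to0$. All the sums below are stopped at $\vartheta$.

For $t<\vartheta$, Lemma \ref{Lem:Phase} gives $\widehat\Psi(h_t,g_t)=O(N^{-3/2+C\epsilon})$ on the good event. Apply Corollary \ref{Cor:Ito} to local lifts of $\Phi$, and let $\beta(\theta)$ be the integrand in the definition of $c$. Since $D\Phi(\hh_\theta)=\ell_\theta$, we get
\[
\widehat\Phi(h_{t+1},g_{t+1})-\widehat\Phi(h_t,g_t)-\omega=\frac{\beta(\theta_t)}N+M_{t+1}+M'_{t+1}+O(N^{-3/2+C\epsilon}).
\]
Here $M_{t+1}:=D\Phi(\mc Th_t)\xi_{t+1}$, and the $M'_{t+1}=\Op(N^{-1})$ are martingale differences. Summed over $TN$ steps, the last two terms tend to $0$ in probability. Moreover $\theta_{t+1}-\theta_t-\omega\to0$ uniformly on the good event, and the rotation is uniquely ergodic. Hence, for every continuous $\psi$,
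\begin{equation}\label{Eq:Average}
\frac1N\sum_{t<\tau N}\psi(\theta_t)\longrightarrow\tau\int_\T\psi\qquad\text{in probability, uniformly for }\tau\le T .
\end{equation}
In particular, the drift converges to $c\tau$.

It remains to compute the bracket of $\sum M_t$. Put $\gamma_{t+1}:=D\Phi(\mc Th_t)^{\otimes2}g_{t+1}$ and $\gamma_0:=D\Phi(h_0)^{\otimes2}g_0$. On the good event, the functionals $D\Phi(\mc Th_t)D\mc T(h_t)$ and $D\Phi(\mc Th_{t-1})$ are both within $O(N^{-1/2+C\epsilon})$ of $D\Phi(h_t)$. So \eqref{Eq:Cov} gives
\[
\E[M_{t+1}^2|\mc F_t]=\gamma_t-\E[\gamma_{t+1}|\mc F_t]+\frac1N\ell_{\theta_t+\omega}^{\otimes2}Q(\hh_{\theta_t})+O(N^{-3/2+C\epsilon}).
\]
As before, the terms in $\gamma$ telescope up to a martingale with increments $\Op(N^{-1})$, which is negligible. By \eqref{Eq:Average} the bracket converges to $\sigma^2\tau$; in particular $\sigma^2\ge0$.

Since $M_t=\Op(N^{-1/2})$, the martingale central limit theorem applies. Therefore $\widehat\Phi(h_t,g_t)-t\omega$ converges in law to $\theta_*+c\tau+\sigma W(\tau)$. The differences $\widehat\Phi(h_t,g_t)-\theta_t$ and $\mu_t-\hh_{\theta_t}$ tend to $0$ in probability, uniformly for $t\le TN$. Skorokhod's representation completes the proof.
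\end{proof}

\subsection{An example with an explicit diffusion constant}

\begin{example}
In \eqref{Eq:Family} take $n=1$, an irrational $\omega$, a number $\beta\in(1,3/2]$, and
\[
\Theta(m)=e^{2\pi i\omega}\,\frac m{10|m|}\tanh(10\beta|m|).
\]
The map $\Theta$ rotates by $\omega$ the attracting circle $|m|=m_*$, where $m_*>0$ solves $\tanh(10\beta m_*)=10m_*$. Put $\hh_\theta:=\hh(m_*e^{2\pi i\theta})$. Let $\alpha_\theta(m):=\im(me^{-2\pi i\theta})/(2\pi m_*)$ be the differential of the angle. Let $P_\theta^j$ be the product of the transfer operators $P_{\hh_{\theta+i\omega}}$, $0\le i<j$, which decays exponentially on $C_0^r$.

By \eqref{Eq:Explicit}, $L_\theta v=P_{\hh_\theta}v+\iota(D\Theta\,m(v))$ and $P_{\hh_\theta}\iota=0$. The derivative $D\Theta$ preserves the angular component and contracts the radial one. It follows that (C) holds with
\[
\ell_\theta(v)=\sum_{j\ge0}\alpha_{\theta+j\omega}\big(m(P_\theta^jv)\big),
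\]
which is smooth in $\theta$ by the argument of Lemma \ref{Lem:Phase}.

Apply \eqref{Eq:Qell} with $\ell=\ell_{\theta+\omega}$ and $h=\hh_\theta$. Then $\phi(y)=\sin(2\pi(y-\theta))/(2\pi m_*)$. The function $h\phi$ is a trigonometric polynomial of degree $2$ with zero mean, so $P_h(h\phi)=0$. Hence
\[
\sigma^2=\int\phi^2\hh_\theta=\frac1{8\pi^2m_*^2}.
\]
The mean field of the infinite system is quasi-periodic for all time. In the deterministic system of $N$ maps its phase has, at time $\tau N$, an asymptotically Gaussian spread with variance $\tau/(8\pi^2m_*^2)$.
\end{example}

\begin{thebibliography}{99}

\bibitem{BL} W. Bahsoun, C. Liverani, \emph{Mean field coupled dynamical systems: bifurcations and phase transitions}, arXiv:2402.11076.

\bibitem{BKZ} J.-B. Bardet, G. Keller, R. Zweim\"uller, \emph{Stochastically stable globally coupled maps with bistable thermodynamic limit}, Comm. Math. Phys. 292 (2009).

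\bibitem{BGP} L. Bertini, G. Giacomin, C. Poquet, \emph{Synchronization and random long time dynamics for mean-field plane rotators}, Probab. Theory Related Fields 160 (2014).

\bibitem{BD} J. Br\"ocker, G. Del Magno, \emph{Asymptotic stability of the optimal filter for random chaotic maps}, Nonlinearity 30 (2017).

\bibitem{CGT1} R. Castorrini, S. Galatolo, M. Tanzi, \emph{The differential of self-consistent transfer operators and the local convergence to equilibrium of mean field strongly coupled dynamical systems}, arXiv:2407.09314.

\bibitem{CGT2} R. Castorrini, S. Galatolo, M. Tanzi, \emph{Stability of fixed points for nonlinear selfconsistent transfer operators via cone contractions}, arXiv preprint (2024).

\bibitem{Ch} R. Cheng, \emph{Propagation of chaos and Gaussian fluctuations for mean-field coupled maps}, arXiv:2608.25772.

\bibitem{Da} D. A. Dawson, \emph{Critical dynamics and fluctuations for a mean-field model of cooperative behavior}, J. Stat. Phys. 31 (1983).

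\bibitem{ETT} S. Ekstroem, M. Tanzi, G. Tenaglia, \emph{Uniformly expanding coupled maps: self-consistent transfer operators and propagation of chaos}, arXiv:2209.13571.

\bibitem{EM} A. El Alaoui, A. Montanari, \emph{An information-theoretic view of stochastic localization}, IEEE Trans. Inform. Theory 68 (2022).

\bibitem{EN} R. S. Ellis, C. M. Newman, \emph{Limit theorems for sums of dependent random variables occurring in statistical mechanics}, Z. Wahrsch. Verw. Gebiete 44 (1978).

\bibitem{JS} J. Jacod, A. N. Shiryaev, \emph{Limit Theorems for Stochastic Processes}, 2nd ed., Springer, 2003.

\bibitem{Ke} G. Keller, \emph{An ergodic theoretic approach to mean field coupled maps}, in Fractal Geometry and Stochastics II, Birkh\"auser, 2000.

\bibitem{Kh} R. Khasminskii, \emph{Stochastic Stability of Differential Equations}, 2nd ed., Springer, 2012.

\bibitem{KS} K. Krzy\.zewski, W. Szlenk, \emph{On invariant measures for expanding differentiable mappings}, Studia Math. 33 (1969).

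\bibitem{LP} E. Lu\c{c}on, C. Poquet, \emph{Periodicity and longtime diffusion for mean field systems in $\R^d$}, arXiv preprint (2021).

\bibitem{Mo} A. Montanari, \emph{Estimating random variables from random sparse observations}, Eur. Trans. Telecommun. 19 (2008).

\bibitem{OSY} W. Ott, M. Stenlund, L.-S. Young, \emph{Memory loss for time-dependent dynamical systems}, Math. Res. Lett. 16 (2009).

\bibitem{PK} A. S. Pikovsky, J. Kurths, \emph{Do globally coupled maps really violate the law of large numbers?}, Phys. Rev. Lett. 72 (1994).

\bibitem{Ta} M. Tanzi, \emph{Mean-field coupled systems and self-consistent transfer operators: a review}, arXiv:2211.11245.

\bibitem{TT} G. Tenaglia, M. Tanzi, \emph{Uniform in time propagation of chaos for noisy mean-field coupled maps}, arXiv:2609.05769.

\end{thebibliography}

\end{document}
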